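\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Ai}{Ai}

\title{A two-term asymptotic formula for graphical partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p(n)$ be the probability that a uniformly random partition of an even integer $n$ is the degree sequence of a simple graph. Melczer, Michelen and Mukherjee proved that $p(n)=O(n^{-0.003})$ and asked for the true rate of decay. We show that
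$p(n)=C_0n^{-\theta/4}-C_1n^{-(\theta+1)/4}+O(n^{-(\theta+1)/4-\delta})$
with $C_0,C_1,\delta>0$. The exponent $\theta/4=0.079\ldots$ is determined by an explicit delay equation. The proof combines a second-order comparison between an integrated random walk and a killed diffusion with a lower bound on the spectral gap of that diffusion.
\end{abstract}

\maketitle

\section{Introduction}

A partition is \emph{graphical} when its parts are the vertex degrees of some simple graph. Its size must then be even, and the remaining obstructions were found by Erd\H{o}s and Gallai. We use their criterion in the following form, where $\lambda'$ is the conjugate of $\lambda$.

\begin{lemma}[Erd\H{o}s--Gallai \cite{EG}]\label{lem:EG}
Let $\lambda$ be a partition of an even integer whose Durfee square has side $d$. Then $\lambda$ is graphical if and only if
$\sum_{i\le k}(\lambda_i'-\lambda_i-1)\ge0$ for every $k\le d$.
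\end{lemma}

Write $p(n)$ for the proportion of partitions of an even integer $n$ which are graphical. Wilf conjectured that $p(n)\to0$. Erd\H{o}s and Richmond \cite{ER} gave a lower bound of order $n^{-1/2}$. Pittel proved the conjecture in \cite{P99}, and in \cite{P18} he obtained the bound $\exp(-0.11\log n/\log\log n)$. The best upper bound in the literature, to our knowledge, is the estimate $O(n^{-0.003297\ldots})$ of Melczer, Michelen and Mukherjee \cite{MMM}. They asked whether $p(n)=n^{-\alpha+o(1)}$ for some $\alpha$, and for the value of $\alpha$. Our main result answers both questions and gives the first two terms of $p(n)$.

\begin{theorem}\label{thm:main}
There are constants $\theta,C_0,C_1,\delta>0$ such that, for even $n$,
$$p(n)=C_0\,n^{-\theta/4}-C_1\,n^{-(\theta+1)/4}+O\big(n^{-(\theta+1)/4-\delta}\big).$$
\end{theorem}

Thus $n^{\theta/4}p(n)$ approaches its limit from below, at a distance of exact order $n^{-1/4}$. The exponent is identified by the next theorem. Recall that $f$ is \emph{completely monotone} if $(-1)^kf^{(k)}\ge0$ for all $k\ge0$.

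\begin{theorem}\label{thm:theta}
There is exactly one function $w$ on $(-1,\infty)$ with completely monotone derivative such that
\begin{equation}\label{eq:delay}
w(s)\int_{s-1}^{s+1}w(u)\,du=2s\qquad(s>0).
\end{equation}
Its only zero is $-\theta$, and $0.316<\theta<0.318$.
\end{theorem}

We encode Lemma \ref{lem:EG} as the event that an integrated random walk stays nonnegative. Balister et al.\ \cite{BDGJS} used a related encoding for graphic sequences of a given length. The Gaussian limit of our walk is, on a logarithmic time scale, the process $\int_0^tB_s\,ds/s$ of \cite{MMM}, and $\theta$ is its decay rate when it is killed at zero. Any other decay rate $\mu$ of the killed process may contribute a term $n^{-\mu/4}$. Theorem \ref{thm:main} therefore requires that $\Re\mu>\theta+1$ for all of them, and we deduce this from \eqref{eq:delay}.

Several tools come from earlier work. The conditioning of independent variables is Fristedt's device \cite{F}, and the Poisson limit of the longest rows and columns underlies \cite{P99,P18}. The comparison with the diffusion follows Lindeberg's method; compare the treatment of integrated walks by Denisov and Wachtel \cite{DW}. Equation \eqref{eq:delay} resembles the delay Painlev\'e equation of \cite{QCS} and arises as a compatibility condition, in the spirit of the Lax equations of Menon and Srinivasan \cite{MS}. The only numerical input is the approximate values of eight integrals of elementary functions, in Lemmas \ref{lem:digits} and \ref{lem:rouche}.

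\section{Graphical Partitions and a Killed Diffusion}

This section contains the proofs of both theorems. The positive constants $c,C$ may change from line to line. We write $\omega(x)=(1+|x|)^k$, where the large integer $k$ may also change.

\subsection{Reducing to a random walk}

To a partition $\lambda$ with Durfee square of side $d$ attach the sets
$$A=\{\lambda_i-i+1:i\le d\},\qquad B=\{\lambda_i'-i:i\le d\}\setminus\{0\}.$$
These are its Frobenius coordinates, up to a shift. The map is a bijection onto the pairs of finite sets of positive integers with $|B|-|A|\in\{0,-1\}$, and $\lambda$ has size $N=\sum_{j\in A}j+\sum_{j\in B}j$. By the usual description of weak majorization \cite[\S4.B]{MOA}, the inequalities of Lemma \ref{lem:EG} are equivalent to
$$\sum_{j\in B}(j-k)^+\ge\sum_{j\in A}(j-k)^+\qquad\text{for all }k\ge0 .$$

For small $\eps>0$, let $A$ and $B$ contain each $j\ge1$ independently with probability $1/(1+e^{\eps j})$. A pair then has probability proportional to $e^{-\eps N}$. Define $\Delta$ and $T$ by $\Delta=\eps/2=e^{-2T}$, call $t_j=T-j\Delta$ the \emph{grid times}, and put
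$$\xi_j=\mathbf 1_B(j)-\mathbf 1_A(j),\qquad V_t=\sum_{t_j\le t}\xi_j,\qquad Z_t=\int_{-\infty}^tV_s\,ds,\qquad X_t=e^{-t}(Z_t,V_t).$$
The steps $\xi_j$ are independent and symmetric, with
\begin{equation}\label{eq:a}
\E\xi_j^2=2\Delta e^{2t_j}a(t_j),\qquad a(t)=(1+e^{2(t-T)})^{-2}.
\end{equation}
Let $\cE_t$ be the event that $Z\ge0$ on $(-\infty,t]$. For even $n$ we have shown that
\begin{equation}\label{eq:ratio}
p(n)=\frac{\P(\cE_T,\ V_T\in\{0,-1\},\ N=n)}{\P(V_T\in\{0,-1\},\ N=n)}.
\end{equation}

It is convenient to remove the barrier from the last few steps. Fix an integer $m\asymp e^{6T/5}$, set $T'=t_m$, and let $F$ be the indicator of $\cE_{T'}\cap\{V_T\in\{0,-1\}\}$. Most of our work goes into the following estimate.

\begin{prop}\label{prop:walk}
There are $c_0,c_1,\delta>0$ such that
$$\E F=e^{-(1+\theta)T}\big(c_0-c_1e^{-T}+O(e^{-(1+\delta)T})\big).$$
\end{prop}

We write $U\lessapprox U'$ if $|U|\le C_\kappa e^{\kappa T}U'$ for every $\kappa>0$. A quantity is \emph{negligible} if it is $O(e^{-MT})$ for every $M$.

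\subsection{The limiting diffusion}

The Gaussian analogue of $X_t=(z_t,v_t)$ is
$$dz=(v-z)\,dt,\qquad dv=-v\,dt+\sqrt{2a(t)}\,d\mathsf B ,$$
with $\mathsf B$ a Brownian motion. Kill it at the first time $\tau$ that $z<0$, and let all test functions vanish on $\{z<0\}$. Write $Q_{s,t}$ for the killed transition operators, and $P_t$ for those obtained when $a$ is replaced by $1$. Set
$$L=\partial_v^2+(v-z)\partial_z-v\partial_v,\qquad \cY=\partial_t+(v-z)\partial_z-v\partial_v,\qquad \cL_a=\cY+a\,\partial_v^2,$$
so that $\cL_1=\partial_t+L$. Near the origin $L$ is a perturbation of the Kolmogorov operator $K=\partial_v^2+v\partial_z$. Paths leave the half-plane through $\Gamma_-=\{z=0,\ v<0\}$. We measure distance to the origin by
$$r=r(z,v)=\min\{1,(z^2+v^6)^{1/6}\}.$$

For $\delta<1$ the set $\{r\le\delta\}$ has area $\asymp\delta^4$. The explicit Gaussian transition densities therefore give, for $x\neq0$,
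\begin{gather}
\E_x\,r(X_t)^{-\gamma}\le C(t+r(x)^2)^{-\gamma/2}\qquad(t\le1,\ 0<\gamma<4),\label{eq:green}\\
\P_x\big(r(X_s)\le\delta\text{ for some }s\le t\big)\le C_{x,t}\,\delta^2.\label{eq:hit}
\end{gather}
For \eqref{eq:hit}, note that a path entering $\{r\le\delta\}$ stays in $\{r\le2\delta\}$ for time $c\delta^2$ with probability at least $1/2$, while the expected time spent there is $O(\delta^4)$. Both bounds hold for the process generated by $K$. Its density is $O(t^{-2})$, so there we may take $t=\infty$ in \eqref{eq:hit}.

Let $\varpi$ be the invariant Gaussian law for $L$. Call $\mu\in\mathbb C$ a \emph{decay rate} if $P_tf=e^{-\mu t}f$ for all $t$ and some nonzero $f\in L^2(\varpi)$.

\begin{lemma}\label{lem:spec}
There is a real decay rate $\theta\ge0$ such that all the others have larger real part, and these real parts form a discrete set. All eigenfunctions have polynomial growth. If $g>0$ and every other decay rate has $\Re\mu>\theta+g$, then for $|f|\le\omega$,
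\begin{equation}\label{eq:spec}
|P_tf-e^{-\theta t}\nu(f)h|\le Ce^{-(\theta+g)t}\omega .
\end{equation}
Here $h$ is an eigenfunction for $\theta$, positive on $\{z>0\}$ and increasing in $z$ and $v$. The measure $\nu$ has a positive density on $\{z>0\}$, all moments, and $\nu(h)=1$.
\end{lemma}

\begin{proof}
The kernel of $P_t$ is positive on $\{z>0\}^2$ and is dominated by the unkilled kernel, which is Hilbert--Schmidt on $L^2(\varpi)$. By Jentzsch's theorem \cite[V.6.6]{Sch}, the spectral radius of a compact operator with positive kernel is a simple, strictly dominant eigenvalue with positive left and right eigenfunctions. This gives the assertions on decay rates and the $L^2(\varpi)$ version of \eqref{eq:spec}.

The mean of $X_t$ is at most $2e^{-t/2}|x|$ in norm. So at time $s=1+2\log(1+|x|)$ we have $|P_sf(x)|\le C\|f\|_{L^2(\varpi)}$. This shows that eigenfunctions grow polynomially, and it gives \eqref{eq:spec} for $t\ge s$ once $k\ge2(\theta+g)$. For $t\le s$ both terms on the left are $O(e^{k(s-t)/2})$, which suffices. Finally $h$ is increasing because $P_t1$ is.
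\end{proof}

From now on $\theta$ denotes this decay rate. Give $\partial_v,\cY,\partial_z$ the weights $1,2,3$. We say that $u$ has \emph{size $M$ at scale $\ell$} if each product of these fields of total weight $j$, applied to $u$, is $O_j(M\ell^{-j})$. Both $M$ and $\ell$ may depend on $(t,x)$. We call $u$ \emph{flat} if it is smooth on $\{z\ge0\}\setminus\{0\}$ and vanishes to infinite order on $\Gamma_-$. The \emph{$\ell$-cylinder} at $(t,x)$ is obtained by changing $v$ by at most $c\ell$ and $z$ by at most $c\ell^3$, and then following $\pm\cY$ for time at most $c\ell^2$.

\begin{lemma}\label{lem:reg}
Let $u$ be a locally bounded solution of $\cL_au=f$ on $\{z>0,\ t<t_*\}$ which tends to $0$ on $\Gamma_-$, with $f$ flat. Then $u$ is flat. Put $\ell=\min\{r,\sqrt{t_*-t}\}$. If $|u|\le M$ and $f$ has size $M\ell^{-2}$ at scale $\ell$ on the $\ell$-cylinder at $(t,x)$, then $u$ has size $M$ at scale $\ell$ at $(t,x)$. The same holds for $\cL_1$.
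\end{lemma}

\begin{proof}
If the cylinder meets $\{z=0\}$, then $v$ has constant sign on it. When $v<0$, extending $u$ and $f$ by zero gives a solution on the whole cylinder. When $v>0$, extend $f$ smoothly, and extend $u$ by the Feynman--Kac formula with zero data on the new part of the boundary. Paths cross $z=0$ only in the increasing direction, so this does not change $u$ on $\{z>0\}$.

In the variables $e^t(z,v)$, a Galilean translation and a dilation now reduce us to $\partial_t+v\partial_z+\tilde a(t)\partial_v^2$ on a fixed cylinder, where $\tilde a\asymp1$ has bounded derivatives. The claim is the interior estimate for this hypoelliptic operator.
\end{proof}

The lemma applies to locally bounded expectations of the killed process, because $\tau\to0$ in probability as the starting point approaches $\Gamma_-$. It also applies to solutions of $(L-s)u=f$, by considering $e^{-st}u$.

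Let $\cS^\beta$ be the class of flat functions of $x$ for which every $r^{3i+j-\beta}\partial_z^i\partial_v^ju$ is bounded by a polynomial. All eigenfunctions lie in $\cS^0$. Fix for now a small $g$ as in Lemma \ref{lem:spec}, and let $\cR=\{\Re s>-\theta-g\}\setminus\{-\theta\}$.

\begin{lemma}\label{lem:max}
\begin{enumerate}
\item If $u\in\cS^{-3/2}$, $s\in\cR$ and $Lu=su$, then $u=0$.
\item If $u\in\cS^{-3/2}$ and $(L+\theta)u\ge0$, then $u$ is a multiple of $h$.
\item If $u\in\cS^{-5/2}$, $u\ge-C\omega r^{-3/2}$, $s>-\theta$ and $(s-L)u\ge0$, then $u\ge0$.
\item For $f\in\cS^{-1/2}$ and $s\in\cR$, the equation $(s-L)u=f$ has a solution $R_sf\in\cS^0$, analytic in $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply It\^o's formula to $u\in\cS^{-3/2}$ until $r\le\delta$. By \eqref{eq:hit} the stopped paths contribute $O(\delta^{1/2})$, so
$$e^{-st}P_tu-u=\int_0^te^{-st'}P_{t'}(L-s)u\,dt' .$$
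Let $t\to\infty$ and use \eqref{eq:spec}. This gives (1). It gives (2) because for $s=-\theta$ the left side stays bounded, while the right side diverges unless $(L+\theta)u=0$. In case (3) the same argument gives $u\ge-e^{-st}P_tu^-\to0$. For (4) take
$$R_sf=\int_0^\infty e^{-st}\big(P_tf-e^{-\theta t}\nu(f)h\big)\,dt+\frac{\nu(f)h}{s+\theta}.$$
This is $O(\omega)$ by \eqref{eq:green} and \eqref{eq:spec}, so Lemma \ref{lem:reg} applies, locally uniformly in $s$.
\end{proof}

\subsection{The exponent and the spectral gap}

Here we prove Theorem \ref{thm:theta}, together with the following bound.

\begin{prop}\label{prop:gap}
Every decay rate $\mu\ne\theta$ satisfies $\Re\mu>\theta+1$.
\end{prop}

We begin with the behavior of solutions at the origin. For $\Re p>0$ let
$$\Phi_p=\int_0^\infty y^{p-1}e^{-y^3z}\Ai(yv)\,dy,\qquad \Phi=\Phi_{5/2},\qquad \Psi=\int_0^\infty y^{-1/2}e^{-y^3z}\Ai'(yv)\,dy .$$
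Then $K\Phi_p=0$, $K\Psi=\Phi$ and $\partial_z\Psi=-\partial_v\Phi$. Under $(z,v)\mapsto(\delta^3z,\delta v)$, the functions $\Phi_p$ and $\Psi$ are homogeneous of degrees $-p$ and $-1/2$. Writing $\Ai(-y)=\sum_\pm e^{\pm i\pi/3}\Ai(e^{\pm i\pi/3}y)$ and rotating contours shows that they are smooth up to $\Gamma_-$, that $\Psi=0$ there, and that
$$\kappa(p):=\Phi_p(0,-1)=2\cos\frac{\pi(p-1)}3\cdot\frac{\Gamma(p)}{3^{(p+2)/3}\,\Gamma(\frac{p+2}3)} .$$
Since $\kappa(5/2)=0$, we get $\Phi\in\cS^{-5/2}$ and $\Psi\in\cS^{-1/2}$.

The next lemma is a simple case of the boundary expansions of Kim and Weidner \cite{KW}. We prove it from the hitting law of integrated Brownian motion, which goes back to McKean \cite{McK} and Lachal \cite{La}.

\begin{lemma}\label{lem:corner}
We have $\Phi\ge0$. If $u\in\cS^0$ and $Lu\in\cS^{-1/2}$, then near the origin
$$\partial_zu=\Lambda(u)\Phi+O(r^{-3/2})\qquad\text{and}\qquad u=O(r^{1/2}).$$
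The functional $\Lambda$ is linear, and $\Lambda(u)\ge0$ when $u\ge0$.
\end{lemma}

\begin{proof}
Run the process generated by $K$ from a point $x$ with $z>0$, and let $-Y$ be its velocity when it reaches $z=0$. Optional stopping and \eqref{eq:hit} give $\Phi_p(x)=\kappa(p)\E_xY^{-p}$ for $0<\Re p<2$. On vertical lines $\Phi_p(x)$ decreases rapidly and $1/\kappa$ grows polynomially. Invert the Mellin transform and move the contour to $\Re p=4$, crossing the simple pole at $5/2$. We find that $Y$ has density
$$c_*\Phi(x)y^{3/2}+O_x(y^3),\qquad c_*=-1/\kappa'(5/2)>0 .$$
In particular $\Phi\ge0$.

We may assume that $u$ has compact support. Put $f=-Ku\in\cS^{-1/2}$, and let a subscript $\delta$ denote translation by $\delta$ in $z$. It\^o's formula gives
$$\frac{u_\delta(x)-u(x)}\delta=\frac{\E_xu(\delta,-Y)}\delta+\E_x\int_0^\tau\frac{f_\delta-f}\delta(X_t)\,dt .$$
The last integrand is $O(r^{-7/2})$ and has bounded support. By \eqref{eq:green}, the last term converges as $\delta\to0$ to a limit which is $O(r(x)^{-3/2})$. Flatness gives $|u(\delta,-y)|\le C\min\{1,\delta^2y^{-6}\}$, so the first term on the right is
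$$\Phi(x)\cdot\frac{c_*}\delta\int_0^\infty u(\delta,-y)y^{3/2}dy+O_x(\delta^{1/3}).$$
The coefficient of $\Phi(x)$ must therefore converge, and its limit is $\Lambda(u)$.

Integrating $\partial_zu=O(r^{-5/2})$ gives $u=O(r^{1/2})$ for $v\le0$. On the segment $z=\delta^3$, $|v|\le\delta$ the equation gives $\partial_v^2u=O(\delta^{-3/2})$, so $u=O(\delta^{1/2})$ on the whole segment. Another integration in $z$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:ladder}
There is an analytic function $W$ on $\cR$ such that $w(s)=W'(s+1)$ satisfies \eqref{eq:delay} and $w'$ is completely monotone on $(-1-\theta,\infty)$. If $\mu$ is a decay rate with $\Re\mu\le\theta+1$, then $\mu\ne\theta+1$ and $W'(1-\mu)=0$. In particular $w(-\theta)=0$.
\end{lemma}

\begin{proof}
Let $H_s=\Phi+\frac12v^2\Phi-z\partial_v\Phi+(s-1)\Psi$. Then $KH_s=(z\partial_z+v\partial_v+s)\Phi$, so $(L-s)H_s\in\cS^{-1/2}$. For $s\in\cR$ define
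$$U_s=R_s(L-s)H_s,\qquad G_s=H_s+U_s,\qquad W(s)=\Lambda(U_s).$$
All the bounds above are locally uniform in $s$, so $W$ is analytic and $\partial_s$ commutes with $\Lambda$. Writing $\dot G_s=\partial_sG_s$, we have $LG_s=sG_s$ and $(L-s)\dot G_s=G_s$. For real $s>-\theta$, Lemma \ref{lem:max}(3) and induction give $(-\partial_s)^jG_s\ge0$ for all $j\geq 0$. As $\partial_s^jG_s=\partial_s^jU_s$ for $j\ge2$, the function $W''$ is completely monotone.

Put $D_1=\partial_z+2\partial_v-2v$ and $D_2=\partial_v-2v+2z$. Direct computation gives
\begin{gather*}
[L,\partial_z]=\partial_z,\quad[L,\partial_v]=\partial_v-\partial_z,\quad[L,D_1]=-D_1,\quad[L,D_2]=-D_1-D_2,\\
[D_1,\partial_z]=0,\qquad D_1\partial_v-\partial_zD_2=2(L-1).
\end{gather*}
We claim that, whenever the indices lie in $\cR$,
\begin{align}
\partial_z\dot G_s+\partial_vG_s&=W'(s)\,G_{s+1},\label{eq:l1}\\
D_1\dot G_s+D_2G_s&=W'(s)\,G_{s-1},\label{eq:l2}\\
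D_1G_{s+1}-\partial_zG_{s-1}&=\big(W(s+1)-W(s-1)\big)G_s.\label{eq:l3}
\end{align}
By the commutation relations, both sides of each line solve the same equation $Lu=s'u$. On the left the terms of degree $-7/2$ cancel because $\partial_z\Psi=-\partial_v\Phi$. By Lemma \ref{lem:corner} the two sides then differ by $O(r^{-3/2})$, so they agree by Lemmas \ref{lem:reg} and \ref{lem:max}(1). Now apply $D_1$ to \eqref{eq:l1} and $\partial_z$ to \eqref{eq:l2}, subtract, and use \eqref{eq:l3}. The result is
$$2(s-1)=W'(s)\big(W(s+1)-W(s-1)\big),$$
which is \eqref{eq:delay}.

Let $Lf=-\mu f$ with $f\ne0$ and $\Re\mu\le\theta+1$, and put $s=1-\mu$. Then $(L-s)\partial_zf=0$ and $(L-s)\partial_vf=-\partial_zf$. If $s\ne-\theta$, Lemma \ref{lem:max}(1) gives $\partial_zf=\Lambda(f)G_s$ and then $\partial_vf=-\Lambda(f)\dot G_s$. Since $f$ is not constant, $\Lambda(f)\ne0$. Equality of mixed partial derivatives and \eqref{eq:l1} give $W'(s)=0$.

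If $s=-\theta$, apply Lemma \ref{lem:max}(2) to a multiple of $\partial_zf-\Lambda(f)G_1$. This shows that $\Lambda(f)=0$ and that $\partial_zf$ is a multiple of $h$. Applying it to $\partial_vf$ then shows that $\partial_zf=0$ and that $\partial_vf$ is a multiple of $h$. But now $f$ vanishes for $v<0$, so $\partial_vf=0$ and $f=0$, a contradiction.
\end{proof}

We next solve \eqref{eq:delay}. Put
$$\eta(t)=\frac{\sinh t-t}{\sinh t+t},\qquad\text{so that}\qquad 0\le\eta(t)\le\frac{t^2}{12}.$$

\begin{lemma}\label{lem:volterra}
Equation \eqref{eq:delay} has only one solution with $w'$ completely monotone on $(-1,\infty)$. For $\Re s>-1$ it is given by
\begin{equation}\label{eq:w}
w(s)=\frac1{2\sqrt\pi}\int_0^\infty\big(1-e^{-st}(1-\eta(t))(1-f(t))\big)\frac{dt}{t^{3/2}},
\end{equation}
where $0\le f(t)\le\min\{1,t^4/4320\}$ and, with $\phi=\eta(1-f)$,
\begin{equation}\label{eq:volt}
f(t)=\frac{t^{3/2}}{4\pi}\iint_{\substack{u,v>0\\u+v<t}}\frac{\phi(u)\phi(v)-f(u)f(v)}{(uv)^{3/2}\sqrt{t-u-v}}\,du\,dv .
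\end{equation}
\end{lemma}

\begin{proof}
By Bernstein's theorem, $w'(s)=\int e^{-st}\mathsf m(dt)$ for a positive measure $\mathsf m$. Let $\bar w(s)=\frac12\int_{s-1}^{s+1}w$, $\Sigma=(w+\bar w)/2$ and $\Theta=(w-\bar w)/2$. With $S=\sinh t/t$ we have, for $s>0$,
$$\Sigma'=\int e^{-st}\frac{S+1}2\,\mathsf m(dt),\qquad\Theta=\int e^{-st}\frac{S-1}{2t}\,\mathsf m(dt),\qquad\Sigma^2=s+\Theta^2 .$$
Thus $\Sigma$ is increasing and never zero, and $\Sigma^2\to\infty$, so $\Sigma>0$. The reciprocal of a positive function with completely monotone derivative is completely monotone. Hence so is $\Xi=\Sigma-\sqrt s=\Theta^2/(\Sigma+\sqrt s)$, which tends to $0$. Write $\Xi=\int e^{-st}\mathsf n(dt)$. Differentiating gives
$$\tfrac12(S+1)\,\mathsf m(dt)+t\,\mathsf n(dt)=\frac{dt}{2\sqrt{\pi t}} .$$
Both measures are positive, so for some $0\le f\le1$,
$$\Xi=\frac1{2\sqrt\pi}\int_0^\infty e^{-st}f\,\frac{dt}{t^{3/2}},\qquad\Theta=\frac1{2\sqrt\pi}\int_0^\infty e^{-st}\eta(1-f)\,\frac{dt}{t^{3/2}} .$$
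Now $w=\sqrt s+\Xi+\Theta$ is \eqref{eq:w}, and \eqref{eq:volt} is the inverse Laplace transform of
\begin{equation}\label{eq:Xi}
\Xi=(\Theta^2-\Xi^2)/(2\sqrt s).
\end{equation}
Inserting $\phi\le t^2/12$ in \eqref{eq:volt} gives $f\le t^4/4320$. If $f_1,f_2$ are two solutions, then $d=|f_1-f_2|/t^2$ satisfies $d(t)\le C\int_0^td$ on bounded intervals. So $d=0$.
\end{proof}

In the two numerical lemmas we use the identity $1-\eta=4te^{-t}/(1+2te^{-t}-e^{-2t})$, which gives
\begin{equation}\label{eq:eta}
1-\eta\ge4te^{-t}-8t^2e^{-2t}\quad(t>0),\qquad1-\eta\le4te^{-t}\quad(t\ge1/2).
\end{equation}
The range $t<1/2$ contributes less than $10^{-5}$ to each integral of $(1-\eta)f$ below.

\begin{lemma}\label{lem:digits}
We have $w(-0.318)<0<w(-0.316)$.
\end{lemma}

\begin{proof}
For $0<\sigma<1$ we have $2\sqrt\pi\,w(\sigma-1)=J-I_0$, where
$$I_0=\int_0^\infty\big(e^{(1-\sigma)t}(1-\eta)-1\big)\frac{dt}{t^{3/2}},\qquad J=\int_0^\infty e^{(1-\sigma)t}(1-\eta)f\,\frac{dt}{t^{3/2}} .$$
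For $i=1,2$ let $I_i,e_i,d_i$ be the integrals of $\eta,f,\phi$ against $e^{-\sigma t}t^{i-5/2}dt$. Then $I_i-e_i\le d_i\le I_i$. Equation \eqref{eq:Xi} and its derivative read
$$e_1=\frac{d_1^2-e_1^2}{4\sqrt{\pi\sigma}},\qquad e_2=\frac{d_1d_2-e_1e_2}{2\sqrt{\pi\sigma}}+\frac{e_1}{2\sigma}.$$
To within $2\cdot10^{-4}$, the explicit integrals are
$$\begin{array}{c|ccc}
\sigma&I_0&I_1&I_2\\\hline
0.682&0.0334&0.1065&0.1854\\
0.684&0.0224&0.1061&0.1844
\end{array}$$
(After the substitution $t=u^2$ the integrands are even and analytic in $|\Im u|\le1$, and the midpoint rule with step $1/2$ gives this accuracy.)

For $\sigma=0.682$ we obtain $e_1<0.00195$ and $e_2<0.0082$, so $J\le4e_2+10^{-5}<I_0$. For $\sigma=0.684$ the same upper bounds on $e_i$ hold. Hence $d_1\ge0.1039$ and $d_2\ge0.176$, which give $e_1>0.0018$ and $e_2>0.0075$. By \eqref{eq:eta},
\[J\ge4e_2-\frac{\Gamma(11/2)}{540\cdot1.684^{11/2}}>0.024>I_0.\qedhere\]
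\end{proof}

\begin{lemma}\label{lem:rouche}
The function $H(s)=w(s)^2w(s+1)-2w(s)+2sw'(s)$ has exactly one zero in $\Re s\ge-1/3$.
\end{lemma}

\begin{proof}
Let $x=s+1$, so that $\Re x\ge2/3$. Replacing $(1-\eta)(1-f)$ in \eqref{eq:w} by $e^{-t}(1+t+t^2/2)$ produces
$$\tilde w=x^{1/2}-\tfrac12x^{-1/2}-\tfrac18x^{-3/2}.$$
The integrals of $e^{t/3}|1-\eta-e^{-t}(1+t+t^2/2)|$ against $t^{-3/2}dt$ and $t^{-1/2}dt$ are less than $0.09$ and $0.25$, by quadrature. Those of $e^{t/3}(1-\eta)f$ are less than $0.067$ and $0.451$, by \eqref{eq:eta} and $f\le t^4/4320$. Using also $\eta\le t^2/12$, we get
$$|w-\tilde w|\le0.045,\qquad|w'-\tilde w'|\le0.2,\qquad|w(s+1)-x^{1/2}|\le0.04 .$$
Set
$$\tilde H=\tilde w^2x^{1/2}-2\tilde w+2s\tilde w'=x^{-5/2}q(x),\qquad q(x)=x^4-2x^3+\tfrac12x^2+\tfrac14x-\tfrac{23}{64}.$$
Then
$$H-\tilde H=w^2\big(w(s+1)-x^{1/2}\big)+2(w-\tilde w)(\tilde wx^{1/2}-1)+(w-\tilde w)^2x^{1/2}+2s(w'-\tilde w').$$
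Since $|w|^2\le1.8|x|$, $|\tilde wx^{1/2}-1|\le1.54|x|$ and $|s|\le|x|$, we have $|H-\tilde H|\le0.62|x|$.

On the line $x=\frac23+iy$,
$$q(x)=y^4+\tfrac56y^2-\tfrac{1895}{5184}-iy\big(\tfrac23y^2+\tfrac{61}{108}\big).$$
Expanding, and then using the arithmetic--geometric mean inequality,
$$|q(x)|^2-\tfrac15(|x|^8+|x|^6)\ge1.55y^6-0.48y^2+0.108>0 .$$
Thus $|q|^2>0.4|x|^7$, and $|\tilde H|>0.63|x|$ on the line. As $y$ runs from $0$ to $\infty$, the value $q(x)$ starts on the negative axis, stays in the lower half-plane, and gains argument $\pi$. So $q$ has exactly one zero to the right of the line. Since $\tilde H\sim x^{3/2}$ at infinity, Rouch\'e's theorem applies on large half-discs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta} and Proposition \ref{prop:gap}]
Existence and uniqueness of $w$ come from Lemmas \ref{lem:ladder} and \ref{lem:volterra}. The function $w$ is strictly increasing and vanishes at $-\theta$, which Lemma \ref{lem:digits} locates. Dividing \eqref{eq:delay} by $w$ and differentiating gives $H(s)=w(s)^2W'(s)$, and this identity extends to $\cR$. So $H(1-\mu)=0$ for every decay rate with $\Re\mu\le\theta+1$, including $\mu=\theta$. As $\theta<1/3$, Lemma \ref{lem:rouche} leaves room for no other.
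\end{proof}

From now on we use \eqref{eq:spec} with a fixed $g\in(1,3/2)$.

\subsection{Comparison to the diffusion}

Besides $V$ we use a second walk on the same grid. Its step at time $t$ is the difference of two independent Poisson variables of mean $\Delta e^{2t}$, so it satisfies \eqref{eq:a} with $a=1$. Put $\mu_t(f)=\E[f(X_t);\cE_t]$, and define $\mu_t'$ in the same way for the second walk. Let $\bar r=r+e^{-t}$. We first need some rough bounds.

\begin{lemma}\label{lem:rough}
Fix $\theta'<\theta$. For both walks and $0\le s\le t\le T$, and for the diffusion and all $s\le t\le T$,
\begin{equation}\label{eq:apriori}
\E[\omega(X_t);\ z\ge0\text{ on }[s,t]\mid X_s=x]\le Ce^{-\theta'(t-s)}\omega(x).
\end{equation}
For both walks, $0\le t\le T$, every integer $i$ and every interval $I$ of length at least $e^{-3t}$,
\begin{equation}\label{eq:local}
\P(\cE_{t-1},V_t=i)\le Ce^{-(1+\theta')t},\qquad\P(\cE_{t-1},V_t=i,z_t\in I)\le Ce^{-(1+\theta')t}|I|.
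\end{equation}
Consequently $(\mu_t+\mu_t')(\omega\bar r^{-4})\le Ce^{-\theta't}$.
\end{lemma}

\begin{proof}
It suffices to prove \eqref{eq:apriori} with $C=1$ for one large value $S$ of $t-s$, assuming that $T-s$ is large and, for the walks, that $s$ is large. Indeed we may then iterate, and the remaining bounded stretches of time cost a constant factor. By \eqref{eq:spec}, $P_S\omega\le\frac12e^{-\theta'S}\omega$ for large $S$. For large $|x|$ the bound holds even without killing, since the mean contracts by $2e^{-S/2}$ and the noise has bounded moments. For $x$ in a compact set it follows from the invariance principle, since $\{z\ge0\}$ is a closed condition on paths.

The contribution to $(V_t,Z_t)$ of the steps in $(t-1,t]$ has characteristic function bounded by
$$\exp\Big(-c\Delta e^{2t}\sum_{t-1<t_j\le t}\sin^2\frac{\alpha+\beta(t-t_j)}2\Big)\le\exp\big(-ce^{2t}\min\{1,\alpha^2+\beta^2\}\big)$$
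for $|\alpha|\le\pi$ and $|\beta|\le e^{2t}$. Invert in $\alpha$, and smooth with a Fej\'er kernel in $\beta$. Given the past, this bounds the probability that $V_t=i$ by $Ce^{-t}$, and the probability that in addition $Z_t$ lies in a given interval of length $e^{-2t}$ by $Ce^{-4t}$. This proves \eqref{eq:local}. The last claim follows by summing over dyadic values of $r$, with a slightly larger $\theta'$.
\end{proof}

Let $u_y(t,x)$ be the density at $y$ of $v_T$ on the event $\{\tau>T\}$, for the diffusion started at $(t,x)$. The derivative $\rho'(0)$ in the next lemma produces the second term of Theorem \ref{thm:main}.

\begin{lemma}\label{lem:Q}
There is a function $\rho\in C^{1,1/2}$, independent of $T$, with $\rho(0)>0$ and $\rho'(0)>0$, such that for $|y|\le1$ and $t\le T-3$ the difference $u_y-\rho(y)e^{-\theta(T-t)}h$ has size $e^{-(\theta+g)(T-t)}\omega r^{-1/2}$ at scale $r$.
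\end{lemma}

\begin{proof}
Let $u(t)=Q_{t,T-1}f$ with $|f|\le\omega$. For $t\le T-2$, It\^o's formula gives
$$u(t)=P_{T-2-t}\,u(T-2)+\int_t^{T-2}P_{s-t}\big[(a(s)-1)\partial_v^2u(s)\big]ds .$$
By \eqref{eq:apriori} and Lemma \ref{lem:reg}, the bracket is $O(e^{-(2+\theta')(T-s)}\omega r^{-2})$. Use \eqref{eq:green} for $s\le t+1$ and \eqref{eq:spec} for $s>t+1$. Uniformly in $f$, we obtain
\begin{equation}\label{eq:Q}
e^{\theta(T-t)}Q_{t,T-1}f=\nu_*(f)h+O\big(e^{-g(T-t)}\omega r^{-1/2}\big).
\end{equation}
Integrating against $\nu$ shows that $\nu_*$ is the limit in total variation of the positive measures $e^{\theta(T-t)}\nu Q_{t,T-1}$. It is not zero, because from $x=(1,1)$ the velocity stays positive with probability at least $ce^{t-T}$. Put $\rho(y)=\nu_*(u_y(T-1,\cdot))$, so that $\rho(0)>0$. The size estimate follows from \eqref{eq:Q} and Lemma \ref{lem:reg}.

Let $\varphi_t(v,\cdot)$ be the unkilled density of $v_T$ given $v_t=v$. It is normal, with mean $e^{t-T}v$ and variance $\asymp\min\{1,T-t\}$, and
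$$u_y(t,x)=\varphi_t(v,y)-\E[\varphi_\tau(v_\tau,y);\tau<T].$$
Take $t=T-1$. By Rice's formula, $(\tau,v_\tau)$ has density $O(\omega(x))$ on $\{\tau>T-1/2\}$. The heat potential of a bounded source is $C^{1,1/2}$ in space, so $\rho\in C^{1,1/2}$.

Finally, $\partial_y\varphi_t(v,0)$ has the sign of $v$, and $v_\tau<0$. Therefore, for $t\le T-1$,
$$\partial_yu_y(t,x)\big|_{y=0}\ge-Ce^{t-T}|v|+\E\big[|\partial_y\varphi_\tau(v_\tau,0)|;\ T-1<\tau<T\big].$$
Integrate against $e^{\theta(T-t)}\nu$ and let $t\to-\infty$. The first term vanishes because $\theta<1$. The second tends to the $\nu_*$-integral of a positive function. So $\rho'(0)>0$.
\end{proof}

We now test the walks against smooth functions. Let $\chi$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$, and put $\bar u=\chi(e^tr)u$ for $t\ge0$. At grid times define the one-step error
$$\cT u(t,x)=\frac{\E[\bar u(t+\Delta,X_{t+\Delta})\mid X_t=x]-\bar u(t,x)}\Delta-\chi(e^tr)\,\cL_au(t,x).$$
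Define $\cT'$ in the same way from the second walk and $\cL_1$. Since $Z$ is linear between grid times,
\begin{equation}\label{eq:tel}
\mu_{t+\Delta}(\bar u)-\mu_t(\bar u)=\Delta\,\mu_t(\cT u+\chi\cL_au),
\end{equation}
and likewise for $\mu'$. If $u$ is flat and has size $M$ at scale $\ell$, where $ce^{-t}\le\ell\le\bar r$ on the support of $\chi$, then
\begin{equation}\label{eq:taylor}
|\cT u|+|\cT'u|\le CMe^{-2t}(\ell+e^{-t})^{-4},\qquad|\cT u-\cT'u|\le CM\Delta(\ell+e^{-t})^{-4}.
\end{equation}
To see this, note that one step follows $\cY$ for time $\Delta\le e^{-2t}$ and then adds $e^{-t-\Delta}\xi$ to $v$. Expand to second order in $\cY$ and to fourth order in $v$. Odd moments vanish, the variance is given by \eqref{eq:a}, and all higher moments are $O(\Delta e^{2t})$. Derivatives of $\chi$ contribute $O(Me^{2t})$ on $\{r\le e^{-t}\}$. For the second bound, use $|a-1|\le2\Delta e^{2t}$ and couple the steps $\xi,\xi'$ of the two walks so that, for each $j$,
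\begin{equation}\label{eq:couple}
\E[(1+|\xi|+|\xi'|)^j;\ \xi\ne\xi']\le C_j\Delta^2e^{4t}.
\end{equation}
In our applications a step changes $M$ and $\ell+e^{-t}$ by at most a power of $2+|\xi|$, apart from a harmless change of $c$ in \eqref{eq:size} below.

The second walk supplies the constant contributed by the largest parts.

\begin{lemma}\label{lem:b}
There is $b>0$ such that $e^{\theta t}\mu_t'(h)-b\lessapprox e^{-6T/5}$ for grid times $t=3T/5+O(1)$.
\end{lemma}

\begin{proof}
Let $b_\Delta(t)=e^{\theta t}\mu_t'(h)$. Apply \eqref{eq:tel} and \eqref{eq:taylor} to $u=e^{\theta t}h$ and use Lemma \ref{lem:rough}. For every $\kappa>0$ and grid times $0\le t\le t'<T$, this gives
\begin{equation}\label{eq:cauchy}
|b_\Delta(t')-b_\Delta(t)|\le C_\kappa e^{-(2-\kappa)t}.
\end{equation}

Define $b(t)$ like $b_\Delta(t)$, for the continuous-time walk which makes jumps $+1$ and $-1$ each at rate $e^{2t}$. The functional $h(X_t)\mathbf 1_{\cE_t}$ increases if we move positive jumps to the previous grid time, move negative jumps to the next one, and add positive jumps at time $t$. It decreases if we do the opposite. In both cases we get independent Poisson counts whose means are $1+O(\Delta)$ times those of the second walk. The total mean is $O(e^{2t})$, so the likelihood ratio is $1+O(\Delta e^t)$ in $L^2$. Hence
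$$|b(t)-b_\Delta(t)|\le C\Delta e^{(1+\theta)t}.$$

The offset of the grid plays no role here, so letting $\Delta\to0$ shows that $b(t)$ satisfies \eqref{eq:cauchy}. It therefore converges at that rate to some $b$. With probability at least $ce^{-t}$ the velocity stays nonnegative and $v_t\ge1$. So $b(t)\ge ce^{-t}$, which rules out $b=0$. The lemma follows because $\theta<1/3$.
\end{proof}

Next we compare the two walks. Let $g_t=e^{(2-\theta)t}\,\cT'(e^{\theta t}h)$. By Lemmas \ref{lem:reg} and \ref{lem:corner}, $h$ has size $\omega r^{1/2}$ at scale $r$, so $|g_t|\le C\omega\bar r^{-7/2}$.

\begin{lemma}\label{lem:two}
For grid times $0\le t\le3T/5$ we have $\mu_t(g_t)-\mu_t'(g_t)\lessapprox e^{(2-\theta)t}e^{-T-T/200}$.
\end{lemma}

\begin{proof}
We first claim that for $|f|\le\omega\bar r^{-4}$,
\begin{equation}\label{eq:tv}
\mu_t(f)-\mu_t'(f)\lessapprox e^{-\theta t}e^{4t-2T}.
\end{equation}
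Couple the steps independently as in \eqref{eq:couple}, and sum over the time $t_j$ of a disagreement. If the step at $t_j$ is fixed to be $i$, the last bound of Lemma \ref{lem:rough} still holds, with a factor polynomial in $|i|$ and $t_j^-$. This follows by applying \eqref{eq:apriori} before and after $t_j$ and omitting one factor from the characteristic function. Summing \eqref{eq:couple} gives $O(\Delta e^{4t})$, which proves \eqref{eq:tv}. This settles the case $t\le T/4$.

Now let $T/4\le t\le3T/5$. Put $\delta=e^{-T/50}$ and $\psi=\frac1{12}\chi(r/\delta)\partial_v^4h$. Two more terms of Taylor's formula give $g_t=\psi+O(\delta^{-6}e^{-T/2}\omega)$ on $\{r\ge\delta\}$. Also $|L\psi|\le C\delta^{-6}\omega$, so $\psi_1=P_{\delta^7}\psi$ is within $C\delta\omega$ of $\psi$. By \eqref{eq:local},
$$(\mu_t+\mu_t')(|g_t-\psi_1|)\lessapprox e^{-\theta t}\delta^{1/2}.$$
The function $u(s)=P_{t-s}\psi_1$ solves $\cL_1u=0$ and has size $\delta^{-4}e^{-\theta(t-s)}\omega$ at scale $\delta^4r$. For $T/4\le s\le t$, both $e^{-2s}$ and $|a(s)-1|$ are $O(e^{-T/2})$. Sum \eqref{eq:tel} over this range for both walks, and apply \eqref{eq:tv} at its left end. This gives
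$$\mu_t(\psi_1)-\mu_t'(\psi_1)\lessapprox e^{-\theta t}\delta^{-20}e^{-T/2}.$$
Hence $\mu_t(g_t)-\mu_t'(g_t)\lessapprox e^{-\theta t}e^{-T/100}$. The lemma is the geometric mean of this bound and \eqref{eq:tv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:walk}]
Let $u=u_0+u_{-e^{-T}}$ and $\bar\rho=\rho(0)+\rho(-e^{-T})$, and write $s=T-t$. By Lemmas \ref{lem:reg} and \ref{lem:rough}, at scale $\min\{r,\sqrt s\}$ the function $u$ has size
\begin{equation}\label{eq:size}
e^{-\theta's}\omega\quad(s\ge1),\qquad s^{-1/2}e^{-cv^2/s}\quad(s\le1).
\end{equation}
So \eqref{eq:taylor} and \eqref{eq:local} give
\begin{equation}\label{eq:drift}
\mu_t(|\cT u|)\lessapprox e^{-\theta T}e^{-2t}(1+s^{-2})\qquad(0\le t<T').
\end{equation}

We start with the last $m$ steps. Let $\gamma=T-T'\asymp e^{-4T/5}$, and let $F'$ be the conditional expectation of $F$ given the walk up to time $T'$. We claim that
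\begin{equation}\label{eq:end}
\E\big|e^TF'-\bar u(T',X_{T'})\mathbf 1_{\cE_{T'}}\big|\lessapprox e^{-\theta T}(m^{-1}+\gamma^{3/2})\asymp e^{-\theta T}e^{-6T/5}.
\end{equation}
Both terms are negligible unless $|v_{T'}|\le T\gamma^{1/2}$. The steps are symmetric, so the local limit theorem for their sum has error $O(m^{-3/2})$. By \eqref{eq:local} this accounts for $m^{-1}$. The killing and the cutoff in $\bar u$ have a negligible effect unless also $z_{T'}\le T^2\gamma^{3/2}$. On that set both terms are $O(\gamma^{-1/2})$, which accounts for $\gamma^{3/2}$.

By \eqref{eq:tel}, \eqref{eq:drift} and \eqref{eq:end}, at the last grid time $t_*\le3T/5$ we have
$$e^T\E F-\mu_{t_*}(\bar u)\lessapprox e^{-\theta T}e^{-6T/5}.$$

Put $u^*=\bar\rho\,e^{-\theta(T-t)}h$. Sum \eqref{eq:tel} from the first nonnegative grid time to $t_*$, once for $(\mu,u)$ and once for $(\mu',u^*)$, and subtract. The initial terms differ by $\lessapprox e^{-(\theta+g)T}$, by Lemma \ref{lem:Q} and \eqref{eq:tv}. The summands differ by $\Delta$ times
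$$\mu_t\big(\cT(u-u^*)\big)+\mu_t\big((\cT-\cT')u^*\big)+(\mu_t-\mu_t')(\cT'u^*).$$
By Lemma \ref{lem:Q}, \eqref{eq:taylor} and Lemma \ref{lem:two}, this is
$$\lessapprox e^{-\theta T}\big(e^{-g(T-t)-3t/2}+e^{-2T}+e^{-T-T/200}\big).$$
Since $1<g<3/2$, the total is $O(e^{-(\theta+1+\delta)T})$ for some $\delta>0$. By \eqref{eq:local} we may remove the cutoff from $\mu'_{t_*}(\bar u^*)$. Lemma \ref{lem:b} then gives
$$e^{(1+\theta)T}\E F=b\bar\rho+O(e^{-(1+\delta)T}).$$
As $\bar\rho=2\rho(0)-\rho'(0)e^{-T}+O(e^{-3T/2})$, the proposition holds with $c_0=2b\rho(0)$ and $c_1=b\rho'(0)$.
\end{proof}

\subsection{Fixing the size}

It remains to condition on $N=n$ without losing the second term. Given the steps $\xi$, the characteristic function of $N$ at $\zeta$ is a product $\prod_j\phi_j$, where $\phi_j$ depends only on $|\xi_j|$. If $\xi_j=0$, then $j$ lies in both sets or in neither. Hence
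\begin{equation}\label{eq:phi}
|\phi_j|\le e^{-c\sin^2(\zeta j)}\qquad\text{if }\xi_j=0\text{ and }1\le\eps j<2 .
\end{equation}

\begin{lemma}\label{lem:cov}
For $\zeta=y\eps^{3/2}$ with $|y|\le2T$, up to a negligible error,
$$\E[Fe^{i\zeta N}]-\E F\,\E e^{i\zeta N}\lessapprox e^{-(2+\theta)T}e^{-cy^2}.$$
\end{lemma}

\begin{proof}
Outside an event of negligible probability, the factors in \eqref{eq:phi} have product at most $Ce^{-cy^2}$, even if one of them is omitted. They belong to times in $(T-1,T-1/2]$, and they supply the factor $e^{-cy^2}$ in each case below.

Let $Y_t=\bar u(t,X_t)\mathbf 1_{\cE_t}$, with $u$ as in the previous proof. Write $e^TF$ as the sum of the initial value of $Y$, the drift terms $\Delta\,\cT u(t,X_t)\mathbf 1_{\cE_t}$, the martingale increments of $Y$, and the two terms $e^TF'-Y_{T'}$ and $e^T(F-F')$. We bound the covariance of each with $e^{i\zeta N}$.

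By Chernoff's bound, the centered contribution to $\zeta N$ of the times up to $t\ge0$ is $\lessapprox e^{t-T}$, outside an event of negligible probability. So the initial value and the drift terms with $t\le T-1$ gain a factor $e^{t-T}$ over their $L^1$ norms. By \eqref{eq:drift} they contribute $\lessapprox e^{-(1+\theta)T}$. The later drift terms and $e^TF'-Y_{T'}$ are small enough in $L^1$, by \eqref{eq:drift} and \eqref{eq:end}. The centered contribution to $\zeta N$ of the times after $T'$ is $\lessapprox\gamma^{3/2}$, which takes care of $e^T(F-F')$.

Consider finally the martingale increment at $t_j$. The two values of $\phi_j$ differ by at most $|\zeta|j\lessapprox e^{-T}$. Since $\phi_j$ is even in $\xi_j$, its conditional covariance with the increment is at most $|\zeta|j\,\E\xi_j^2$ times a second difference of $\bar u$ in $v$ with spacing $e^{-t_j}$. By \eqref{eq:size} and \eqref{eq:local}, the expectation of this is
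$$\lessapprox\Delta\,e^{-(1+\theta)T}\big(1+(T-t_j)^{-1}\big).$$
Summing over $j$ completes the proof.
\end{proof}

The error in Lemma \ref{lem:cov} is as large as the term we are looking for. Analyticity in $\eps$ provides the missing power saving.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\eps=\pi/\sqrt{6n}$, so that $\E N=n+O(\eps^{-1})$ and $\operatorname{Var}N\asymp\eps^{-3}$. For $|\zeta|\le T\eps^{3/2}$, Taylor's formula gives
\begin{equation}\label{eq:char}
\E e^{i\zeta(N-n)}=e^{-\zeta^2\operatorname{Var}N/2}\big(1+O(T^3e^{-T})\big).
\end{equation}

By \eqref{eq:phi}, $\E\prod_j|\phi_j|$ is negligible unless $\zeta$ is within $T\eps^{3/2}$ of $\pi\mathbb Z$. So $\P(N=n\mid\xi)\lessapprox\eps^{3/2}$, up to a term of negligible mean. If $F=1$ and $\cE_T$ fails, then $z_T\lessapprox\gamma^{3/2}$ outside an event of negligible probability. By \eqref{eq:local}, the numerator of \eqref{eq:ratio} therefore differs from $\E[F;N=n]$ by $\lessapprox\eps^{3/2}e^{-(1+\theta)T}e^{-6T/5}$.

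We compute $\E[F;N=n]$ by Fourier inversion. The range $T\eps^{3/2}\le|\zeta|\le1$ is negligible, as just noted. For $1\le|\zeta|\le\pi$, condition on the sites $j\ge m$ and write the indicator of $V_T\in\{0,-1\}$ as a Fourier integral in $\alpha$. The remaining sites give a factor at most $\exp(-c\sum_{j<m}\sin^2\frac{\alpha+\zeta j}2)\le e^{-cm}$. So only $|\zeta|\le T\eps^{3/2}$ matters.

Keep $m$ fixed, and let $\mathcal F(\eps')$ be the value of $\E F$ at parameter $\eps'$. This function is analytic for $\Re\eps'>0$, and
$$\E[Fe^{i\zeta N}]=\mathcal F(\eps-i\zeta)\,\E e^{i\zeta N}.$$
Put
$$\mathcal M(\eps')=c_0(\eps'/2)^{(1+\theta)/2}-c_1(\eps'/2)^{(2+\theta)/2},\qquad D(x)=e^{(2+\theta)T}(\mathcal F-\mathcal M)(\eps+\eps^{3/2}x).$$
By Proposition \ref{prop:walk}, $D=O(e^{-\delta T})$ on $[-T,T]$. Apply Lemma \ref{lem:cov} at the real parameters $\eps+\eps^{3/2}\Re x$, where $|\E e^{i\zeta N}|\ge e^{-Cy^2}$. For fixed $\kappa>0$ this gives $D\lessapprox e^{C\kappa^2T}$ on the disc $|x|\le2\kappa\sqrt T$. In each half-disc, the diameter has harmonic measure bounded below as seen from points with $|x|\le\kappa\sqrt T$. Since $\log|D|$ is subharmonic, for small $\kappa$ we get $D=O(e^{-cT})$ at those points. For $\kappa\sqrt T\le|y|\le T$, Lemma \ref{lem:cov} gives directly $D(-iy)\,\E e^{i\zeta N}\lessapprox e^{-c\kappa^2T}$.

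Thus we may replace $\mathcal F(\eps-i\zeta)$ by $\mathcal M(\eps-i\zeta)$ in the Fourier integral, with relative error $O(e^{-(1+c)T})$. Expand $\mathcal M$ about $\eps$. The linear term is odd in $\zeta$, so by \eqref{eq:char} it and the remainder have relative contribution $\lessapprox e^{-2T}$. The numerator of \eqref{eq:ratio} is therefore
$$\frac{\mathcal M(\eps)}{\sqrt{2\pi\operatorname{Var}N}}\big(1+O(e^{-(1+c)T})\big).$$

For the denominator, $\mathcal F$ is replaced by
$$\prod_{j\ge1}(1-e^{-j\eps'})^{-1}(1+e^{-j\eps'})^{-2}=\sqrt{2\eps'/\pi}\,\big(1+O(|\eps'|)\big),$$
by the modular transformation of the partition generating function, and the same inversion applies. Dividing,
$$p(n)=\sqrt\pi\,b\,e^{-\theta T}\Big(\rho(0)-\tfrac12\rho'(0)e^{-T}+O(e^{-(1+c)T})\Big).$$
Since $e^{-T}=(\pi^2/24n)^{1/4}$ and $b,\rho(0),\rho'(0)$ are positive, the theorem follows.
\end{proof}

\section{Open Problems}

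Our proof gives $C_0$ and $C_1$ only as limits, and it does not give a useful value of $\delta$. A numerical solution of \eqref{eq:volt}, which we have not made rigorous, gives $\theta\approx0.31697$ and suggests that the next decay rates are $\mu\approx1.58\pm0.55i$. If so, the third term of $p(n)$ should oscillate in $\log n$.

\begin{problem}
Does $p(n)$ have a complete asymptotic expansion in the powers $n^{-(\mu+j)/4}$, possibly with logarithms, where $\mu$ runs over the decay rates and $j$ over the nonnegative integers?
\end{problem}

The paper \cite{MMM} also bounds the probability that two random partitions are comparable in the dominance order, which we have not treated. Our second term comes from the asymmetry of the condition $V_T\in\{0,-1\}$, and comparability has no such asymmetry.

\begin{problem}
Is the probability that two independent uniform partitions of $n$ are comparable equal to $Cn^{-\theta/2}(1+o(n^{-1/4}))$?
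\end{problem}

\end{document}
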